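\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem{claim}[thm]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PROB}{\mathbb{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Packing hypertrees and degenerate graphs]{Packing hypertrees and degenerate graphs\\ of arbitrary maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $k$ and $\eps>0$, if $n$ is sufficiently large then $\binom{kn+k-1}{k-1}$ copies of any tight $k$-uniform tree with $n$ edges pack into the complete $k$-uniform hypergraph on $\lceil(1+\eps)kn\rceil$ vertices. This is the asymptotic form of the hypergraph Ringel conjecture of Ehard and Joos. Likewise, $2n+1$ copies of any $n$-edge graph of bounded degeneracy pack into the complete graph on $\lceil(2+\eps)n\rceil$ vertices. Neither result restricts the degrees. We reduce both to a labelling problem over a finite field, which we solve by a random greedy algorithm.
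\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-graph} is a $k$-uniform hypergraph, and $K_N^{(k)}$ is the complete $k$-graph on $N$ vertices. We say that $t$ copies of a $k$-graph $F$ \emph{pack} into $K_N^{(k)}$ if $K_N^{(k)}$ contains $t$ pairwise edge-disjoint copies of $F$. The packing is \emph{perfect} if it uses every edge. Throughout, the hypergraphs to be packed have no isolated vertices.

For fixed $F$ and large $N$ such packings are well understood, through work going back to Wilson~\cite{Wilson} and R\"odl~\cite{Rodl}. Much less is known when the size of $F$ is comparable to $N$. The model problem here is Ringel's conjecture~\cite{Ringel} from 1963, that $2n+1$ copies of any $n$-edge tree pack into $K_{2n+1}$. For trees of bounded degree, B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT} proved it asymptotically, and Joos, Kim, K\"uhn and Osthus~\cite{JKKO} proved it exactly for large $n$. Vertices of linear degree needed different ideas. Montgomery, Pokrovskiy and Sudakov~\cite{MPS1} showed that $2n+1$ copies of any $n$-edge tree pack into $K_{2n+o(n)}$. The conjecture was then proved for large $n$ by the same authors~\cite{MPS2} and by Keevash and Staden~\cite{KS}.

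This paper is about the hypergraph version of the problem. A \emph{$k$-tree}, or tight $k$-uniform tree, is a $k$-graph whose edges can be ordered so that each edge after the first consists of a new vertex and $k-1$ vertices of some earlier edge. Thus $2$-trees are ordinary trees. Ehard and Joos~\cite{EJ} proposed the following.

\begin{conj}\label{conj}
If $T$ is a $k$-tree with $n$ edges, then $\binom{kn+k-1}{k-1}$ copies of $T$ pack into $K^{(k)}_{kn+k-1}$.
\end{conj}

Such a packing is perfect, because $n\binom{kn+k-1}{k-1}=\binom{kn+k-1}{k}$. The main theorem of~\cite{EJ} gives the asymptotic form of Conjecture~\ref{conj} for $k$-trees of bounded maximum degree. We prove it for all $k$-trees.

\begin{thm}\label{thm:trees}
For each $k\ge2$ and $\eps>0$ there is $n_0$ such that the following holds for $n\ge n_0$ and $N\ge(1+\eps)kn$. If $T$ is any $k$-tree with $n$ edges, then $\binom{kn+k-1}{k-1}$ copies of $T$ pack into $K_N^{(k)}$.
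\end{thm}

One can also ask how far Ringel's conjecture extends beyond trees within graphs. A graph is \emph{$D$-degenerate} if it has a vertex ordering in which no vertex has more than $D$ earlier neighbours. Kim, K\"uhn, Osthus and Tyomkyn~\cite{KKOT} found near-perfect packings of arbitrary bounded degree graphs. Allen, B\"ottcher, Hladk\'y and Piguet~\cite{ABHP} did so for $D$-degenerate graphs of maximum degree at most $cN/\log N$. Perfect packings under this degree bound and further hypotheses were obtained in~\cite{ABCHPT,ABCT}. The survey~\cite{Survey} describes these results and their hypergraph counterparts, which also restrict the degrees. At the scale of Ringel's conjecture we need no such restriction.

\begin{thm}\label{thm:graphs}
For each $D\in\mathbb N$ and $\eps>0$ there is $n_0$ such that the following holds for $n\ge n_0$ and $N\ge(2+\eps)n$. If $F$ is any $D$-degenerate graph with $n$ edges, then $2n+1$ copies of $F$ pack into $K_N$.
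\end{thm}

Theorem~\ref{thm:graphs} extends the result of~\cite{MPS1} from trees to, for example, all planar graphs. Counting edges shows that the bound on $N$ is asymptotically optimal in both theorems. To our knowledge Theorem~\ref{thm:trees} is new for every $k\ge3$, and Theorem~\ref{thm:graphs} for every $D\ge2$. We do not prove the exact form of Conjecture~\ref{conj}.

\subsection*{Outline of the proof and organisation}
Our starting point is the method of~\cite{ABHP}. There, vertices are embedded at random into their candidate sets. A \emph{diet condition} keeps these sets at their expected sizes, a \emph{cover condition} ensures that the host is used evenly, and a reservoir serves to finish the embedding. As explained in~\cite{ABHP}, this method cannot cope with many vertices of degree $\omega(N/\log N)$, since it distributes them unevenly. In a $k$-tree, a single $(k-1)$-set may lie in every edge.

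We therefore run the method modulo a symmetry which evens out the load. We split the host into a bounded number of copies of a field $\Fp$, and let the polynomials of degree at most $k-2$ act by translation. It then suffices to find a \emph{bounded} number of copies of $F$ whose edges lie in distinct orbits. Each vertex of these copies needs a part and a label in $\Fp$. A finite template distributes the vertices of largest degree among the parts, and most other vertices choose their parts at random. The labels must make certain linear forms take distinct values, and we choose them by a random greedy algorithm. In this setting the cover condition follows from the diet condition by a second moment calculation.

Several ingredients are classical. Generating a packing from base copies is the method of differences of Bose~\cite{Bose}, which Rosa~\cite{Rosa} applied to trees and which underlies~\cite{MPS1,MPS2}. Our group is the polynomial orthogonal array of Bush~\cite{Bush}. Working in small rounds is R\"odl's nibble~\cite{Rodl}, and we use the equalising coin flips familiar from graph colouring~\cite{MR}.

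Section~\ref{sec:prelim} collects our tools. In Section~\ref{sec:reduce} we state the main technical result and introduce the group action. In Section~\ref{sec:proof} we state two main lemmas and deduce the technical result from them. These lemmas are proved in Sections~\ref{sec:diet} and~\ref{sec:template}, and Section~\ref{sec:conclude} contains some closing remarks.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $x=y\pm z$ for $|x-y|\le z$. In a $k$-graph $F$, the degree $\deg(x)$ is the number of edges containing $x$, and two vertices are \emph{neighbours} if some edge contains both. The graph formed by the pairs of neighbours is the \emph{shadow} of $F$. We call $F$ \emph{$D$-degenerate} if its shadow is.

\subsection{Concentration and matchings}
We use the following two results.

\begin{thm}[McDiarmid~\cite{McD}]\label{thm:mcd}
Let $X$ be a function of finitely many independent random variables, such that changing the $i$th variable changes $X$ by at most $a_i$. Then for each $t>0$ we have $\PROB(|X-\mathbb EX|\ge t)\le2\exp(-2t^2/\sum_ia_i^2)$.
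\end{thm}

The next theorem follows from Kahn's extension~\cite{Kahn} of the edge colouring theorem of Pippenger and Spencer~\cite{PS}, by taking a largest colour class.

\begin{thm}\label{thm:PS}
For each $r\ge 2$ and $\zeta>0$ there is $\xi>0$ with the following property. If $H$ is an $r$-graph with all degrees at most $\Delta$, and any two vertices lie together in at most $\xi\Delta$ edges, then $H$ has a matching with at least $(1-\zeta)e(H)/\Delta$ edges.
\end{thm}

\subsection{Two facts about degenerate graphs}

\begin{lem}\label{lem:closure}
Let $G$ be a $D$-degenerate graph and $X\subseteq V(G)$. There is $\overline X\supseteq X$ with $|\overline X|\le(D+1)|X|$ such that each vertex outside $\overline X$ has at most $D$ neighbours in $\overline X$.
\end{lem}
\begin{proof}
Keep adding vertices with more than $D$ neighbours in the current set. After $t$ steps the set spans at least $(D+1)t$ and at most $D(|X|+t)$ edges, so $t\le D|X|$.
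\end{proof}

\begin{lem}\label{lem:colour}
Let $G$ be a $D$-degenerate graph with a partition of its vertex set, and let $Q>D$. There is a proper $Q$-colouring of $G$ in which each part $Y$ contains at most $|Y|/(Q-D)+1$ vertices of each colour.
\end{lem}
\begin{proof}
Colour the vertices in a $D$-degenerate order. Each vertex has at least $Q-D$ permitted colours. Give it one which has so far been used least often in its part.
\end{proof}

\section{Reducing the main theorems}\label{sec:reduce}

Both theorems are special cases of the following result.

\begin{thm}[Main technical result]\label{thm:tech}
For each $k\ge2$, $D\in\mathbb N$ and $\eps>0$ there are $c>0$ and $N_0$ such that the following holds for $N\ge N_0$. Let $F$ be a $D$-degenerate $k$-graph with at most $(1-\eps)N/k$ edges. If $k\ge3$, suppose also that no $k$ vertices of $F$ have more than $cN$ common neighbours. Then at least $(1-\eps)\binom N{k-1}$ copies of $F$ pack into $K_N^{(k)}$.
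\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:trees} and~\ref{thm:graphs}]
We may assume $\eps\le1$. Order the vertices of a $k$-tree by first appearance. The earlier neighbours of a vertex all lie in the first edge containing it, so a $k$-tree is $(k-1)$-degenerate. In particular its shadow contains no $K_{k,k}$, and any $k$ vertices have fewer than $k$ common neighbours. Now apply Theorem~\ref{thm:tech} with $\eps/10$ in place of $\eps$. In both cases $N\ge(1+\eps/2)kn$, so for large $n$ we have $n\le(1-\frac\eps{10})N/k$ and $(1-\frac{\eps}{10})\binom N{k-1}\ge\binom{kn+k-1}{k-1}$.
\end{proof}

We next set up the group action. Let $q\ge k$, and let $p$ be a prime which is large in terms of $q$. Choose distinct $t_1,\dots,t_q\in\Fp$ such that, for all distinct $b,b'\in[q]$, the products
\begin{equation}\label{eq:generic}
\prod_{d\in A}\frac{t_b-t_d}{t_{b'}-t_d}\,,\qquad A\in\binom{[q]\setminus\{b,b'\}}{k-2}\,,
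\end{equation}
are pairwise distinct. This is possible because, after clearing denominators, each requirement says that a nonzero polynomial in $t_1,\dots,t_q$ does not vanish. The product of these polynomials has degree less than $p$, so it does not vanish identically on $\Fp^q$.

We work on the vertex set $[q]\times\Fp$. The vertex $(b,u)$ has \emph{part} $b$ and \emph{label} $u$. Suppose that each $k$-set $B\subseteq[q]$ has a distinguished element $a(B)$, its \emph{apex}. For $b\in B$ put
\[\omega_{B,b}=\prod_{d\in B\setminus\{b\}}(t_b-t_d)^{-1}\qquad\text{and}\qquad c_{B,b}=\omega_{B,b}/\omega_{B,a(B)}\,.\]
A $k$-set of the form $\{(b,u_b):b\in B\}$ is called \emph{transversal}. Its \emph{type} is $B$ and its \emph{value} is $\sum_{b\in B}c_{B,b}u_b$. All the coefficients are nonzero, and $c_{B,a(B)}=1$. The ratio $c_{B,b'}/c_{B,b}$ is the negative of~\eqref{eq:generic} with $A=B\setminus\{b,b'\}$. Hence
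\begin{equation}\label{eq:ratio}
c_{B,b'}/c_{B,b}\ne c_{B',b'}/c_{B',b}\qquad\text{if $B\ne B'$ and $b,b'\in B\cap B'$ are distinct.}
\end{equation}

\begin{lem}\label{lem:translate}
Suppose we have $J$ copies of $F$ on $[q]\times\Fp$, all of whose edges are transversal, and no two of these $Je(F)$ edges agree in both type and value. Then $Jp^{k-1}$ copies of $F$ pack into $K_{qp}^{(k)}$.
\end{lem}
\begin{proof}
Let each polynomial $P$ over $\Fp$ of degree at most $k-2$ act by $(b,u)\mapsto(b,u+P(t_b))$. By Lagrange interpolation, $\sum_{b\in B}\omega_{B,b}P(t_b)$ is the coefficient of degree $k-1$ in $P$, which is zero. So the action preserves types and values. A nonzero $P$ has at most $k-2$ roots, so it fixes no transversal set. Thus the $Jp^{k-1}$ translates of our copies are pairwise edge-disjoint.
\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:proof}

Our first main lemma is used to choose parts. One should think of $S^+$ as the set of vertices of largest degree, and of $O(j,h,\lambda)$ as the set of parts offered, in the $j$th copy, to a vertex which has colour $h$ and forms edges with the members of $\lambda$.

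A \emph{link} on a set $S^+$ is a family $\lambda$ of $(k-1)$-subsets of $S^+$, where we require $|\lambda|\le1$ if $k\ge3$. For $0\le i\le k-1$ let $n_i=\big\lceil\binom q{k-1}/\binom qi\big\rceil$. Note that $n_i\le q^{k-1-i}$.

\begin{lem}[Template lemma]\label{lem:template}
Let $k\ge2$, $Q\in\mathbb N$ and $\zeta>0$, and let $S^+$ be a set of size $s>k$. There are arbitrarily large $q$ for which one can choose $J\in\mathbb N$, injections $\pi_1,\dots,\pi_J\colon S^+\to[q]$, apexes $a(B)$, indices $\iota(j,\lambda)\in[|\lambda|]$ for $j\in[J]$ and nonempty links $\lambda$, and sets $O(j,h,\lambda)\subseteq[q]\setminus\pi_j(S^+)$ for $j\in[J]$, $h\in[Q]$ and all links $\lambda$, with the following properties.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} We have $J\ge(1-\zeta)\binom q{k-1}$, and the sets $\pi_j(e)$ with $j\in[J]$ and $e\in\binom{S^+}k$ are pairwise distinct.
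\item\label{T2} If $A\subseteq S^+$ and $\tau\subseteq[q]$ have size $i\le k-1$, then $\pi_j(A)=\tau$ for at most $n_i$ values of $j$.
\item\label{T3} For each nonempty link $\lambda$ and each $l$, the sets $\pi_j(f)$ with $f\in\lambda$ and $\iota(j,\lambda)=l$ are pairwise distinct.
\item\label{T4} If $f\in\lambda$ and $b\in O(j,h,\lambda)$, then the apex of $\pi_j(f)\cup\{b\}$ is $b$.
\item\label{T5} The sets $O(j,h,\lambda)$ and $O(j,h',\lambda')$ are disjoint if $h\ne h'$. Moreover $|O(j,h,\emptyset)|\ge(1-\zeta)q/Q$, and $|O(j,h,\lambda)|\ge(1-\zeta)q/(kQ)$ for $\lambda\ne\emptyset$.
\item\label{T6} Let $A\subseteq S^+$ have size $i\le k-2$, let $h_1,\dots,h_{k-i}\in[Q]$ be distinct, and let $\lambda_1,\dots,\lambda_{k-i}$ be links. Choose $b_{j,t}\in O(j,h_t,\lambda_t)$ uniformly and independently. Then for each $k$-set $B\subseteq[q]$,
\[\sum_{j\in[J]}\PROB\big(\pi_j(A)\cup\{b_{j,1},\dots,b_{j,k-i}\}=B\big)\le(1+\zeta)k/q\,.\]
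\end{enumerate}
\end{lem}

Our second main lemma is used to choose labels. A \emph{form} is a linear combination of variables over $\Fp$. It \emph{contains} the variables which have nonzero coefficients. When the variables are ordered, the last of these \emph{completes} the form. If $x$ has nonzero coefficients $\alpha$ and $\alpha'$ in the forms $e$ and $e'$, we write
\[\Delta_x(e,e')=e'-(\alpha'/\alpha)e\,.\]
This form does not contain $x$.

\begin{defn}[system]\label{def:system}
An \emph{$(M,\rho,\gamma,\eta)$-system} consists of an ordered set $\cZ$ of variables, a disjoint set $\cW$ of variables, and a finite family of nonzero forms. A form is \emph{early} if all its variables are in $\cZ$, and \emph{late} otherwise. The early forms are partitioned into \emph{early classes}, and the late forms into \emph{late classes}. Each late class $\kappa$ is assigned a \emph{palette} $P(\kappa)$, and each palette $P$ has a weight $\nu_P\ge2\gamma$. We require the following.
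\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} There are at most $M$ classes, $M$ palettes and $M$ different nonzero coefficients. Each form contains at most $M$ variables, and $|\cW|\le Mp$.
\item\label{S2} Each variable in $\cW$ lies in at most $M$ forms, and each variable in $\cZ$ lies in at most $\eta p$ late forms. No two late forms are proportional.
\item\label{S3} For some $r\in[M]$, each variable completes at most $r$ early forms, and each early class has at most $\rho^rp/(4r)$ members.
\item\label{S4} If two early forms $e,e'$ in the same class are completed by the same variable $z$, then $\Delta_z(e,e')$ is a nonzero form, called an \emph{early difference}. Each variable completes at most $\eta p$ distinct early differences.
\item\label{S5} We have $\sum_P\nu_P\le1-2\rho$, and each late class $\kappa$ has at most $(\nu_{P(\kappa)}-2\gamma)p$ members.
\end{enumerate}
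\end{defn}

\begin{lem}[Labelling lemma]\label{lem:label}
For all $M\in\mathbb N$ and $0<\rho,\gamma<\frac12$ there is $\eta>0$ such that the following holds for all sufficiently large primes $p$. For any $(M,\rho,\gamma,\eta)$-system there are pairwise disjoint subsets $R$, $R'$ and $U_P$ (one for each palette) of $\Fp\setminus\{0\}$, and an assignment of labels in $\Fp$ to the variables, such that
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item\label{L1} forms in the same class take distinct values;
\item\label{L2} early forms take values in $R$, and forms in a late class $\kappa$ take values in $U_{P(\kappa)}\cup R'$;
\item\label{L3} each element of $R'$ is the value of at most one form.
\end{enumerate}
\end{lem}

We now fix the constants.

\begin{setting}\label{set}
Given $k$, $D$ and $0<\eps<\frac1{10}$, let
\[\rho=\frac\eps4\,,\quad\zeta=\frac\eps{100}\,,\quad r=8^D\,,\quad Q=\Big\lceil\frac{50D}\eps\Big\rceil\,,\quad\delta=\frac{\rho^r}{32r^2k\,k!\,(2Q)^k}\,.\]
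For each $L\in\mathbb N$ define the following, in order. Let $s=(D+1)L+Q+k$. Take $q$ and a template from Lemma~\ref{lem:template}, with $\binom q{k-1}\ge(1-\zeta)q^{k-1}/(k-1)!$. The palettes are a symbol $0$ and the pairs $(\lambda,l)$, where $\lambda$ is a nonempty link and $l\in[|\lambda|]$. Let $\Pi$ be their number and $\gamma=\eps/(10\Pi)$. Let $M$ be sufficiently large in terms of all these constants, and let $\eta$ be given by Lemma~\ref{lem:label}. Finally let $L'=L'(L)>L$ be sufficiently large in terms of all the preceding constants.

Put $L_0=1$ and $L_{i+1}=L'(L_i)$ for $0\le i<\lceil1/\delta\rceil$. Let $c$ be sufficiently small, and $N_0$ sufficiently large, in terms of all the constants belonging to these $L_i$.
\end{setting}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
We may assume $\eps<\frac1{10}$, and use Setting~\ref{set}. The degrees of $F$ sum to at most $N$. So for some $L=L_i$, with $L'=L_{i+1}$, the degrees lying in $[N/L',N/L)$ sum to at most $\delta N$. From now on we use the constants belonging to this $L$. Let $p$ be the largest prime with $qp\le N$. By the prime number theorem, $qp=(1-o(1))N$, and in particular $N\le2qp$. By~\ref{T1} we have $Jp^{k-1}\ge(1-\eps)\binom N{k-1}$. It is therefore enough to find $J$ copies of $F$ as in Lemma~\ref{lem:translate}.

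\medskip\noindent\textbf{Splitting $F$.}
At most $L$ vertices have degree at least $N/L$. By Lemma~\ref{lem:closure} they lie in a set $S$ of size at most $(D+1)L$ such that every other vertex has at most $D$ neighbours in $S$. Identify $S$ with a subset of $S^+$, and fix distinct $y_1,\dots,y_Q\in S^+\setminus S$. For $x\notin S$ let $\lambda(x)$ be the family of those $f\in\binom S{k-1}$ for which $f\cup\{x\}$ is an edge.

Let $S'$ be the set of vertices outside $S$ of degree at least $N/L'$. Then $|S'|\le L'$, and at most $\delta N$ edges meet $S'$. Let $Z$ consist of those $x\notin S$ such that
\begin{itemize}
\item $\deg(x)>1/\delta$, or
\item $x$ lies in an edge meeting $S'$, or
\item $k\ge3$ and $|\lambda(x)|\ge2$.
\end{itemize}
A vertex of the last kind has at least $k$ neighbours in $S$, so there are at most $s^kcN\le\delta N$ of these. Hence $S'\subseteq Z$ and $|Z|\le(k+2)\delta N\le2k\delta N$. Put $W=V(F)\setminus(S\cup Z)$, and note that $\lambda(x)$ is a link for each $x\in W$.

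Apply Lemma~\ref{lem:closure} to $S'$ in the subgraph of the shadow induced by $Z$. This gives $S'\subseteq Z_0\subseteq Z$ with $|Z_0|\le(D+1)L'$. Order $Z$ by listing $Z_0$ and then $Z\setminus Z_0$, each in a $D$-degenerate order. Each $z\in Z$ now has at most $3D$ neighbours which lie in $S$ or precede $z$ in $Z$.

There are four kinds of edges. A \emph{skeleton} edge is contained in $S$. An \emph{early} edge is contained in $S\cup Z$ but not in $S$. A \emph{heavy} edge has one vertex in $W$ and $k-1$ in $S$. Every other edge is \emph{light}; it meets $W$, avoids $S'$, and has at most $k-2$ vertices in $S$. Each $z\in Z$ is the last vertex of fewer than $r=8^D$ early edges, so there are at most $2kr\delta N$ early edges.

Let $m_0$ be the number of light edges, and let $w(\lambda)$ be the number of $x\in W$ with $\lambda(x)=\lambda$. Each vertex counted by $w(\emptyset)$ lies in a light edge, so $w(\emptyset)\le km_0$. Put $\sigma_0=km_0/(qp)$, and $\sigma_\lambda=kw(\lambda)/(qp)$ for $\lambda\ne\emptyset$. Counting light and heavy edges gives
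\[\sigma_0+\sum_{\lambda\ne\emptyset}|\lambda|\sigma_\lambda\le\frac{k\,e(F)}{qp}\le1-0.9\eps\,.\]
We give the palettes the weights
\[\nu_0=(1+\tfrac\eps{10})\sigma_0+3\gamma\qquad\text{and}\qquad\nu_{(\lambda,l)}=(1+\tfrac\eps{10})\sigma_\lambda+3\gamma\,.\]
They sum to at most $1-0.8\eps+0.3\eps=1-2\rho$.

\medskip\noindent\textbf{Choosing the parts.}
By Lemma~\ref{lem:colour}, the shadow restricted to $Z\cup W$ has a proper colouring $\chi$ with colour set $[Q]$ in which, for each $\lambda$, at most $w(\lambda)/(Q-D)+1$ vertices $x\in W$ with $\lambda(x)=\lambda$ get any one colour. In copy $j\in[J]$, we assign parts as follows, making all random choices independently.
\begin{itemize}
\item A vertex $x\in S$ gets the part $\pi_j(x)$.
\item A vertex $x\in S'$ gets the part $\pi_j(y_{\chi(x)})$.
\item A vertex $x\in Z\setminus S'$ gets a uniformly random part in $O(j,\chi(x),\emptyset)$.
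\item A vertex $x\in W$ gets a uniformly random part in $O(j,\chi(x),\lambda(x))$.
\end{itemize}
By~\ref{T5}, the vertices of each edge get distinct parts, so each edge has a type. Note that in copy $j$ the parts in $\pi_j(S)$ are used only by $S$.

The vertices of $S$ will have label $0$ in every copy. For the other labels we introduce variables $u_{j,x}$, which lie in $\cZ$ if $x\in Z$ and in $\cW$ if $x\in W$. We order $\cZ$ first by $j$ and then by the order on $Z$. Our forms are the variables themselves, and the values of the early and light edges in each copy. They are grouped into the following classes.
\begin{enumerate}[label=(\alph*)]
\item For each type $B$, the values of the early edges of type $B$, over all copies, make up an early class.
\item For each $j$ and $b$, the variables $u_{j,x}\in\cZ$ with $x$ in part $b$ make up an early class.
\item For each type $B$, the values of the light edges of type $B$, over all copies, make up a late class with palette $0$.
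\item For each $j$, $b$ and $\lambda$, the variables $u_{j,x}\in\cW$ with $x$ in part $b$ and $\lambda(x)=\lambda$ make up a late class. Its palette is $0$ if $\lambda=\emptyset$, and $(\lambda,\iota(j,\lambda))$ otherwise.
\end{enumerate}
Heavy edges need no forms of their own. By~\ref{T4}, the value of a heavy edge $f\cup\{x\}$ in copy $j$ is just $u_{j,x}$.

\begin{claim}\label{cl:system}
For some choice of the parts, this is an $(M,\rho,\gamma,\eta)$-system.
\end{claim}
\begin{proof}
We first bound the expected class sizes. Here $O(1)$ denotes a quantity bounded independently of $N$.

Only $O(1)$ edges lie inside $S\cup S'$. Any other early edge has some number $i\le k-1$ of vertices in $S\cup S'$, and in copy $j$ their parts are $\pi_j(A)$ for a fixed $i$-set $A\subseteq S^+$. By~\ref{T2} and~\ref{T5}, the expected number of copies in which this edge has type $B$ is at most
\[\tbinom ki\,n_i\,(k-i)!\,(2Q/q)^{k-i}\le k!\,(2Q)^k/q\,.\]
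So a class in (a) has expected size at most $2kr\delta N\cdot k!(2Q)^k/q+O(1)\le\rho^rp/(8r)+O(1)$. A class in (b) has expected size at most $|S'|+2Q|Z|/q$, which obeys the same bound.

By~\ref{T6}, a class in (c) has expected size at most $(1+\zeta)km_0/q=(1+\zeta)\sigma_0p$. For (d), by~\ref{T5} only vertices of one colour can be sent to part $b$ in copy $j$. So for $\lambda\ne\emptyset$ the expected size is at most
\[\Big(\frac{w(\lambda)}{Q-D}+1\Big)\frac{kQ}{(1-\zeta)q}\le(1+\tfrac\eps{10})\sigma_\lambda p+O(1)\,.\]
For $\lambda=\emptyset$ the factor $k$ is absent from the left side, and $w(\emptyset)\le km_0$ gives the bound $(1+\frac\eps{10})\sigma_0p+O(1)$.

Changing the random part of $x$ in one copy changes the size of any class by at most $\deg(x)<N/L'$. The squares of these bounds sum to at most $JN^2/L'\le4Jq^2p^2/L'$. The number of classes does not depend on $L'$. By Theorem~\ref{thm:mcd} and the choice of $L'$, we can therefore fix the parts so that no class size exceeds its expectation by more than $\frac12\min(\gamma,\delta)p$. Then~\ref{S3} and~\ref{S5} hold.

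Condition~\ref{S1} holds by the choice of $M$. For~\ref{S2}, a variable in $\cW$ lies in at most $1/\delta+1$ forms. Light edges avoid $S'$, so a variable in $\cZ$ lies in at most $N/L'\le\eta p$ late forms. Suppose two late forms contain the same variables. Then they come from light edges of one copy which share at least two vertices outside $S$, and differ inside $S$. These edges have different types, so by~\eqref{eq:ratio} the forms are not proportional.

It remains to check~\ref{S4}. Two forms $e,e'$ as there come from early edges of the same type in the same copy. These edges agree inside $S$, so they differ outside $S$. Thus $\Delta_z(e,e')=e'-e$ is nonzero, and all its nonzero coefficients are of the form $\pm c_{B,b}$. If it is completed by $u_{j,y}$ with $y\in Z_0$, then it contains only variables $u_{j,y'}$ with $y'\in Z_0$. There are $O(1)$ such forms. If $y\notin Z_0$, then $\deg(y)<N/L'$. One of the two edges contains $y$, and given that edge there are at most $r$ choices for the other. So $u_{j,y}$ completes at most $2rN/L'\le\eta p$ early differences.
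\end{proof}

\noindent\textbf{Choosing the labels.}
Apply Lemma~\ref{lem:label}. Two vertices of one copy which lie in the same part get different labels. This follows from~\ref{L1} if their variables are in the same class, and from~\ref{L2} and~\ref{L3} otherwise. So we have $J$ copies of $F$ with transversal edges.

Suppose that two of their edges have the same type $B$ and the same value $v$. By~\ref{L2}, one of the following cases occurs.
\begin{itemize}
\item We have $v=0$. Then both are skeleton edges, contradicting~\ref{T1}.
\item We have $v\in R$ or $v\in U_0$. Then both edges are early or both are light, contradicting~\ref{L1}.
\item We have $v\in U_{(\lambda,l)}$. Then the edges are heavy, say $f\cup\{x\}$ in copy $j$ and $f'\cup\{x'\}$ in copy $j'$, where $\lambda(x)=\lambda(x')=\lambda$ and $\iota(j,\lambda)=\iota(j',\lambda)=l$. By~\ref{T4}, both $x$ and $x'$ lie in part $a(B)$. Hence $\pi_j(f)=\pi_{j'}(f')$, and~\ref{T3} gives $j=j'$ and $f=f'$. So $u_{j,x}$ and $u_{j,x'}$ are different members of one class with the same value, contradicting~\ref{L1}.
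\item We have $v\in R'$. By~\ref{L3}, the values of the two edges are given by the same form. So both are heavy edges of one copy, at the same vertex of $W$. But such edges have different types.
\end{itemize}
Thus Lemma~\ref{lem:translate} applies.
\end{proof}

\section{Diet and cover for linear forms}\label{sec:diet}

In this section we prove Lemma~\ref{lem:label}. Given $M$, $\rho$ and $\gamma$, choose $\theta$, then $\xi$, then $\eta$, each sufficiently small in terms of the constants before it, and let $p$ be large. In this section, constants in $O(\cdot)$ depend only on $M,\rho,\gamma,\theta$. We write $o(1)$ for a quantity which, given these four constants, can be made arbitrarily small by taking $\xi$ small and $p$ large.

Each variable in $\cW$ shares a form with at most $M^2$ others. So we can split $\cW$ into $T=\lceil2M/\theta\rceil$ possibly empty sets $W_1,\dots,W_T$, each of size at most $\theta p$, such that no form contains two variables of the same $W_t$. We label the variables in the order $\cZ,W_1,\dots,W_T$, ordering each $W_t$ arbitrarily.

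Once the other variables of a form $e$ are labelled, its value is an affine bijection $a_e\colon\Fp\to\Fp$ of the label of the variable completing it. We will often use that two distinct affine maps agree at no more than one point.

\subsection{Safe labels}
A \emph{late pair} is an ordered pair $(e,e')$ of distinct late forms completed by the same variable $x$. Its \emph{offset} is $\Delta_x(e,e')$, which is a nonzero form by~\ref{S2}. If $x\in W_t$, then all variables of the offset are labelled before $W_t$. There are at most $M^3p$ late pairs. A variable in $\cZ$ completes the offsets of at most $2M\eta p$ late pairs, and a variable in $\cW$ those of at most $2M^2$.

At any moment, call $v\in\Fp$ \emph{saturated} if at least $\xi p$ late pairs have an offset whose value is already determined and equals $v$. At most $M^3/\xi$ elements are saturated. A label is \emph{safe} for the next variable $y$ if it gives no early difference completed by $y$ the value $0$, and gives no offset completed by $y$ the value $0$ or a saturated value. The number of unsafe labels is at most
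\begin{equation}\label{eq:unsafe}
\eta p+2M\eta p\,(1+M^3/\xi)\quad\text{if }y\in\cZ\,,\qquad 2M^2(1+M^3/\xi)\quad\text{if }y\in\cW\,.
\end{equation}

We only ever use safe labels. Consequently no offset takes the value $0$, and each value is taken by the offsets of at most $\xi p+2M\eta p\le2\xi p$ late pairs. For a late pair $(e,e')$, the \emph{relative map} $a_{e'}a_e^{-1}$ is $v\mapsto(\alpha'/\alpha)v+\Delta_x(e,e')$, and there are at most $M^2$ possible slopes. So when we come to label $W_t$, the following hold for the forms completed by $W_t$.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The forms $e$ completed by any one variable have pairwise distinct maps $a_e$.
\item\label{R2} Any affine map is the relative map of at most $2\xi p$ late pairs. For any $v,v'\in\Fp$, at most $2M^2\xi p$ late pairs have a relative map sending $v$ to $v'$.
\end{enumerate}

\subsection{The diet condition and the early forms}

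\begin{defn}[diet condition]
A family of sets $U_i\subseteq\Fp$, with nominal densities $\mu_i$, satisfies the \emph{$\beta$-diet condition} if the following holds. For all $m\le2M$, all indices $i_1,\dots,i_m$ (repetitions allowed), and all pairwise distinct affine bijections $a_1,\dots,a_m$ of $\Fp$,
\begin{equation}\label{eq:diet}
\big|\{u\in\Fp:a_j(u)\in U_{i_j}\text{ for all }j\in[m]\}\big|=(\mu_{i_1}\cdots\mu_{i_m}\pm\beta)p\,.
\end{equation}
\end{defn}

Place each nonzero element of $\Fp$, independently, into at most one of the sets $R$, $R'$ and $U_P$, with probabilities $\rho$, $\rho$ and $\nu_P$ respectively. For all but $O(1)$ elements $u$, the values $a_j(u)$ in~\eqref{eq:diet} are distinct and nonzero. Each random choice affects the count in~\eqref{eq:diet} by at most $2M$, and there are only polynomially many such counts. By Theorem~\ref{thm:mcd} we can fix these sets so that they satisfy the $\sqrt\xi$-diet condition, with the above probabilities as densities. Discarding repeated maps, we obtain the following.
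\begin{enumerate}[label=(R\arabic*),start=3]
\item\label{R3} For any $m\le M$ affine bijections, at least $\rho^mp/2$ elements are sent into $R$ by all of them. The same holds for $R'$.
\end{enumerate}

We now label $\cZ$ greedily. By~\ref{S3} and~\ref{R3}, at least $\rho^rp/2$ labels for the next variable put the values of all the forms it completes into $R$. At most $\rho^rp/4$ labels give one of these forms a value already used in its class. Two of these forms in the same class have distinct maps, since their early difference has a nonzero value. So at most $M^2$ labels give equal values to two such forms. By~\eqref{eq:unsafe} and the choice of $\eta$, some remaining label is safe, and we use it.

\subsection{One round}
In round $t$ we label $W_t$. Most variables will get random labels, and the others will be \emph{diverted} to the reservoir $R'$. For each late class $\kappa$ we maintain a set $U_\kappa\subseteq U_{P(\kappa)}$ of available values, initially equal to $U_{P(\kappa)}$. After round $t$ its nominal density is
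\[\mu_\kappa=\nu_{P(\kappa)}-\frac{\#\{\text{forms of $\kappa$ completed so far}\}}p-\frac{t\gamma}T\,,\]
which is at least $\gamma$ by~\ref{S5}. We show by induction that the following can be achieved after round $t$.
\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} All labels were safe, and \ref{L1}--\ref{L3} hold for the forms completed so far. No completed form of $\kappa$ has its value in $U_\kappa$.
\item\label{I2} The sets $U_\kappa$, with densities $\mu_\kappa$, satisfy the $(t+1)\sqrt\xi$-diet condition.
\item\label{I3} In each round $t'\le t$, at most $4M^2\theta|W_{t'}|/\gamma+\theta p/T$ variables were diverted.
\end{enumerate}
These hold for $t=0$, and for $t=T$ they prove the lemma. So suppose that they hold after round $t-1$. Note that the error $t\sqrt\xi$ in the diet condition is $o(1)$.

Write $\kappa(e)$ for the class of a form $e$. The \emph{candidate set} $C(x)$ of $x\in W_t$ consists of those $u$ such that $a_e(u)\in U_{\kappa(e)}$ for every form $e$ completed by $x$. By~\ref{R1} and~\ref{I2},
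\begin{equation}\label{eq:cand}
|C(x)|=(1\pm o(1))\,p\prod_{e\text{ completed by }x}\mu_{\kappa(e)}\ \ge\ \tfrac12\gamma^Mp\,.
\end{equation}
Each $x\in W_t$ will choose a \emph{proposal} $u_x\in C(x)$, uniformly and independently. We say that $x$ \emph{hits} $(\kappa,v)$ if $a_e(u_x)=v$ for some form $e\in\kappa$ completed by $x$.

Let $E_\kappa$ be the set of forms of $\kappa$ completed in this round, and let $m_\kappa=|E_\kappa|\le M\theta p$. For $v\in U_\kappa$, the \emph{load} $\ell(\kappa,v)$ is the expected number of forms in $E_\kappa$ which take the value $v$ under the proposals. Put
\[\phi_\kappa=\frac{m_\kappa/p+\gamma/T}{\mu_\kappa}\le\frac{2M\theta}\gamma<1\,,\]
so that the nominal density after this round is $(1-\phi_\kappa)\mu_\kappa$. Call $(\kappa,v)$ \emph{overloaded} if $\ell(\kappa,v)>\phi_\kappa$. The round runs as follows.

\begin{enumerate}[label=\arabic*.]
\item Choose the proposals.
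\item Go through $W_t$ in order. Give $x$ the label $u_x$, unless
\begin{enumerate}[label=(\alph*)]
\item $x$ hits an overloaded pair, or
\item $x$ hits a pair which an earlier variable of $W_t$ hits, or
\item $u_x$ is unsafe, or gives equal values to two forms completed by $x$.
\end{enumerate}
In these cases divert $x$. That is, give it the first safe label under which the forms it completes take distinct, previously unused values in $R'$. If no such label exists, give it the first safe label and record a failure.
\item Thin out the sets $U_\kappa$, using independent coins. If $(\kappa,v)$ is overloaded, keep $v$ with probability $1-\phi_\kappa$. Otherwise remove $v$ if $(\kappa,v)$ was hit, and if it was not hit keep $v$ with probability
\[(1-\phi_\kappa)/\PROB\big((\kappa,v)\text{ is not hit}\big)\,.\]
\end{enumerate}
The last ratio is at most $1$, since $(\kappa,v)$ is hit with probability at most $\ell(\kappa,v)\le\phi_\kappa$. Thus every $v\in U_\kappa$ is kept with probability exactly $1-\phi_\kappa$. If no failure is recorded, then~\ref{I1} holds after the round by construction.

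The first claim is our cover condition.

\begin{claim}\label{cl:cover}
The overloaded pairs have total load $o(p)$.
\end{claim}
\begin{proof}
Fix $\kappa$. For $e\in E_\kappa$ and $v\in U_\kappa$ put
\[g_e(v)=\prod_{e'}\frac{\mathbf 1\big[a_{e'}a_e^{-1}(v)\in U_{\kappa(e')}\big]}{\mu_{\kappa(e')}}\le\gamma^{-M}\,,\]
where the product is over all late pairs $(e,e')$. Let $G=\sum_{e\in E_\kappa}g_e$. By~\eqref{eq:cand} we have $\ell(\kappa,v)=(1\pm o(1))G(v)/(\mu_\kappa p)$.

By~\ref{R1}, the relative maps appearing in $g_e$ differ from each other and from the identity. So~\ref{I2} gives $\sum_{v\in U_\kappa}g_e(v)=(\mu_\kappa\pm o(1))p$. For the same reason,
\[\sum_{v\in U_\kappa}g_{e_1}(v)g_{e_2}(v)=(\mu_\kappa\pm o(1))p\]
whenever no relative map appears in both $g_{e_1}$ and $g_{e_2}$. By~\ref{R2}, for each $e_1$ this excludes at most $2M\xi p$ choices of $e_2$, and for these the sum is $O(p)$. Since also $|U_\kappa|=(\mu_\kappa\pm o(1))p$, expanding the square gives
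\[\sum_{v\in U_\kappa}\big(G(v)-m_\kappa\big)^2=o(p^3)\,.\]
By the Cauchy--Schwarz inequality, it follows that
\[\sum_{v\in U_\kappa}\Big|\ell(\kappa,v)-\frac{m_\kappa}{\mu_\kappa p}\Big|=o(p)\,.\]
Each overloaded pair contributes at least $\gamma/T$ to this sum. So there are $o(p)$ of them, and as $m_\kappa/(\mu_\kappa p)\le1$, their total load is $o(p)$. Now sum over the at most $M$ classes.
\end{proof}

\begin{claim}\label{cl:divert}
With probability at least $\frac12$, \ref{I3} holds after the round and no failure is recorded.
\end{claim}
\begin{proof}
By Claim~\ref{cl:cover}, the expected number of variables satisfying (a) is $o(p)$. A pair $(\kappa,v)$ which is not overloaded is hit by an earlier variable with probability at most $\phi_\kappa$, independently of $u_x$. So $x$ satisfies (b) but not (a) with probability at most $2M^2\theta/\gamma$. The set of labels described in (c) depends only on the earlier proposals. By~\eqref{eq:unsafe} and~\ref{R1}, its size is bounded independently of $p$. So by~\eqref{eq:cand} the expected number of variables satisfying (c) is $o(p)$.

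In total we expect at most $2M^2\theta|W_t|/\gamma+o(p)$ diversions. Markov's inequality gives~\ref{I3} with probability at least $\frac12$.

If~\ref{I3} holds, then at most $5M^3\theta p/\gamma$ variables have been diverted in all rounds so far. They use at most $5M^4\theta p/\gamma$ elements of $R'$. These elements rule out at most $5M^5\theta p/\gamma\le\rho^Mp/4$ labels for any one variable. By~\ref{R1}, \ref{R3} and~\eqref{eq:unsafe}, a suitable label always exists.
\end{proof}

\begin{claim}\label{cl:diet}
With probability more than $\frac12$, \ref{I2} holds after the round.
\end{claim}
\begin{proof}
Fix classes $\kappa_1,\dots,\kappa_m$ and distinct affine bijections $a_1,\dots,a_m$, where $m\le2M$. Let $Y$ and $Y'$ be the sets counted in~\eqref{eq:diet} before and after the round. Take $u\in Y$ such that the values $v_i=a_i(u)$ are pairwise distinct; this excludes $O(1)$ elements.

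Let $I$ be the set of those $i$ for which $(\kappa_i,v_i)$ is not overloaded, and let $H_{x,i}$ be the event that $x$ hits $(\kappa_i,v_i)$. The probability that $u\in Y'$ equals a product of coin probabilities multiplied by
\[\prod_{x\in W_t}\Big(1-\PROB\Big(\bigcup_{i\in I}H_{x,i}\Big)\Big)\,.\]
The number $\prod_{i=1}^m(1-\phi_{\kappa_i})$ equals the same product of coin probabilities multiplied by
\[\prod_{x\in W_t}\ \prod_{i\in I}\big(1-\PROB(H_{x,i})\big)\,.\]
Comparing the factors for each $x$ by the Bonferroni inequalities, we see that these two expressions differ by at most
\[\sum_{x\in W_t}\ \sum_{i<i'}\big(\PROB(H_{x,i}\cap H_{x,i'})+\PROB(H_{x,i})\PROB(H_{x,i'})\big)\,.\]
By~\eqref{eq:cand} we have $\PROB(H_{x,i})=O(1/p)$. Since $v_i\ne v_{i'}$, the event $H_{x,i}\cap H_{x,i'}$ requires a late pair completed by $x$ whose relative map sends $v_i$ to $v_{i'}$. By~\ref{R2} there are $O(\xi p)$ such late pairs in total, and each contributes $O(1/p)$. So the difference is $O(\xi)$, and
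\[\mathbb E|Y'|=|Y|\prod_{i=1}^m(1-\phi_{\kappa_i})\pm O(\xi p)\,.\]

Now $|Y'|$ is a function of $O(p)$ independent proposals and coins, each of which affects it by $O(1)$. By Theorem~\ref{thm:mcd}, with probability $1-\exp(-\Omega(\xi p))$ we have $|Y'|=|Y|\prod_i(1-\phi_{\kappa_i})\pm\sqrt\xi\,p$. A union bound over the polynomially many choices of classes and maps proves the claim.
\end{proof}

By Claims~\ref{cl:divert} and~\ref{cl:diet}, some outcome of the round satisfies \ref{I1}--\ref{I3}. This completes the induction, and the proof of Lemma~\ref{lem:label}.\qed

\section{Building the template}\label{sec:template}

In this section we prove Lemma~\ref{lem:template}. Asymptotic notation now refers to $q\to\infty$, with $k$, $Q$, $s$ and $\zeta$ fixed. We first construct the injections and the indices, together with a partition of $[q]$ into \emph{cells} of equal, bounded size.

\subsection{The injections for $k\ge3$}
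Define an auxiliary hypergraph $H$ as follows. Its vertices are the $k$-subsets of $[q]$, and the triples $(A,\tau,m)$ such that $A\subseteq S^+$ and $\tau\subseteq[q]$ have the same size $i\in[k-1]$ and $m\in[n_i]$. For each injection $\pi\colon S^+\to[q]$ and each choice of numbers $m_A\in[n_{|A|}]$, it has an edge consisting of all the triples $(A,\pi(A),m_A)$ and all the sets $\pi(e)$ with $e\in\binom{S^+}k$. The uniformity of $H$ depends only on $s$ and $k$.

Let $\Delta=e(H)/\binom q{k-1}$. A triple with $|A|=i$ has degree $e(H)/\big(\binom qin_i\big)\le\Delta$, and a $k$-set has degree $O(\Delta/q)$. Consider two distinct triples, with first entries $A$ and $A'$. If $A=A'$, they lie in no common edge. If $A\ne A'$ and $|A'|\le k-2$, they lie in at most $\Delta/n_{|A'|}=O(\Delta/q)$ common edges, and similarly if $|A|\le k-2$. Otherwise $|A\cup A'|\ge k$, and they lie in $O(e(H)/q^k)=O(\Delta/q)$ common edges.

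By Theorem~\ref{thm:PS}, for large $q$ there is a matching in $H$ of size $J\ge(1-\zeta)\binom q{k-1}$. Its injections satisfy~\ref{T1}, and~\ref{T2} for $i\ge1$. Since $n_{k-1}=1$, we get $J\le\binom q{k-1}=n_0$, which is~\ref{T2} for $i=0$. We also get~\ref{T3}, with all indices equal to $1$. The cells are the singletons.

\subsection{The injections for $k=2$}
Here links may have several members, and we use an explicit construction. Let $\Gamma=\mathbb Z_{s!}^{S^+}$, with standard generators $\mathbf e_x$ for $x\in S^+$. Let $q$ be a multiple of $|\Gamma|$, and identify $[q]$ with $[q/|\Gamma|]\times\Gamma$. The cells are the sets $\{d\}\times\Gamma$. Let $J=q$, and for $j=(d,g)$ put
\[\pi_j(x)=(d,g+\mathbf e_x)\,.\]
For each $x$ the map $j\mapsto\pi_j(x)$ is a bijection, which gives~\ref{T2}. Since $s!\ge3$, a nonzero difference $\mathbf e_x-\mathbf e_{x'}$ determines $(x,x')$, which gives~\ref{T1}.

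Given a link $\lambda=\{\{x_1\},\dots,\{x_l\}\}$, let $\psi\colon\Gamma\to\mathbb Z_l$ be the homomorphism sending each $\mathbf e_{x_t}$ to $t$ and the other generators to $0$. It exists because $l$ divides $s!$. Identify $\mathbb Z_l$ with $[l]$ and put $\iota((d,g),\lambda)=\psi(g)$. If $g+\mathbf e_{x_t}=g'+\mathbf e_{x_{t'}}$ and $\psi(g)=\psi(g')$, then $t=t'$ and hence $g=g'$. This gives~\ref{T3}.

\subsection{The apexes and the sets of parts}
All the following choices are uniform and independent. If $k\ge3$, choose the apex of each $k$-set at random. If $k=2$, choose one cell at random from each pair of distinct cells, and let every $2$-set meeting both cells have its apex in the chosen cell. Apexes of $2$-sets inside a cell are arbitrary. In addition, for each $j\in[J]$ give each cell a random \emph{$j$-colour} in $[Q]$.

Let $O(j,h,\lambda)$ consist of those $b$ such that the cell of $b$ misses $\pi_j(S^+)$ and has $j$-colour $h$, and $a(\pi_j(f)\cup\{b\})=b$ for all $f\in\lambda$. Then~\ref{T4} and the first part of~\ref{T5} hold.

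If $k=2$, then $\pi_j(S^+)$ lies in a single cell, so the apex conditions for the different $f\in\lambda$ coincide. Thus for every $k$, the set $O(j,h,\lambda)$ is a union of cells. It contains a given cell missing $\pi_j(S^+)$ with probability $z(\lambda)$, where $z(\emptyset)=1/Q$ and $z(\lambda)=1/(kQ)$ otherwise. For fixed $j$, these events for different cells depend on disjoint sets of random choices. By Theorem~\ref{thm:mcd} and a union bound, with probability $1-o(1)$ we have
\begin{equation}\label{eq:O}
|O(j,h,\lambda)|=(1\pm o(1))z(\lambda)q\qquad\text{for all $j$, $h$ and $\lambda$.}
\end{equation}
This gives the rest of~\ref{T5}.

For~\ref{T6}, fix $A$, the $h_t$, the $\lambda_t$ and $B$. Fix also one of the $k!/i!$ ways of splitting $B$ into an $i$-set $\tau$ and a sequence $b_1,\dots,b_{k-i}$. Let $X$ count those $j$ for which $\pi_j(A)=\tau$ and $b_t\in O(j,h_t,\lambda_t)$ for all $t$. If two of the $b_t$ share a cell, then $X=0$, because the $h_t$ are distinct. Otherwise~\ref{T2} gives $\mathbb EX\le n_i\prod_tz(\lambda_t)$.

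The variable $X$ depends on $O(n_i)$ random choices, and we claim that each affects it by $O(1)$. A $j$-colour affects only the term for $j$. If $k\ge3$, the apex of $B'$ affects the term for $j$ only if $\pi_j(f)=B'\setminus\{b_t\}$ for some $t$ and $f\in\lambda_t$. By~\ref{T2} this holds for at most $k$ values of $j$. If $k=2$, the choice for a pair of cells affects only those $j$ lying in one of the two cells.

Since $i\le k-2$, we have $n_i=\Omega(q)$. By Theorem~\ref{thm:mcd} and a union bound, with probability $1-o(1)$ all these variables satisfy $X\le(1+o(1))n_i\prod_tz(\lambda_t)$. Together with~\eqref{eq:O}, this bounds the sum in~\ref{T6} by
\[(1+o(1))\,\frac{k!}{i!}\cdot\frac{n_i}{q^{k-i}}=(1+o(1))\,\frac kq\,.\]
So for large $q$ some outcome has all the required properties.\qed

\section{Concluding remarks}\label{sec:conclude}

\subsection{Constants}
The threshold $N_0$ in Theorem~\ref{thm:tech} comes from iterating the function $L\mapsto L'(L)$ about $1/\delta$ times, and is very large. It would be interesting to replace the error $\eps kn$ in Theorem~\ref{thm:trees} by $n^{1-c}$ for some $c>0$.

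\subsection{Limits of the method}
The group action requires many copies of the same hypergraph. In contrast to~\cite{ABHP,EJ}, we therefore obtain nothing for families of different guests.

For $k\ge3$, the hypothesis on common neighbours in Theorem~\ref{thm:tech} is used only to ensure that links have at most one member. We do not know whether it can be dropped. A test case is the $3$-graph consisting of the edges $xyz_i$, $xy'z_i$ and $yy'z_i$, for three fixed vertices $x,y,y'$ and many vertices $z_i$.

\subsection{Perfect packings}
Our packings use only transversal edges, so they are never perfect. Conjecture~\ref{conj} itself remains open for $k\ge3$. Theorem~\ref{thm:trees} shows that a counterexample, if there is one, could be repaired by adding $o(n)$ vertices to the host.

\end{document}
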